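# On the Onset of Back Reaction in Turbulent Polymer Solutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study two-dimensional turbulence of a dilute polymer solution, described by the coupled Navier–Stokes and Oldroyd-B equations with random kicks at an arbitrary Reynolds number. The accepted theory places the onset of back reaction at the coil-stretch transition, $\lambda_1\tau=1$. We prove that at small concentration and small stress diffusion the threshold is $\Lambda\tau=2$, where $\Lambda$ is the growth rate of the squared deformation integrated over the fluid. Below this threshold the mean polymer stress vanishes as a power of the concentration. Above it the stress exceeds every positive power, uniformly in the diffusivity. We also prove that $\Lambda>2\lambda_1$, so the back reaction sets in strictly before the coil-stretch transition.

## I. Introduction

This paper concerns the point at which dissolved polymers begin to act on a turbulent flow. Velocity gradients stretch a molecule, and its elasticity restores it within a time $\tau$. The stretched molecules produce a stress $\Pi$. Its natural unit is the thermal stress $\Pi_0$, which is proportional to the concentration. The polymers are passive if their effect disappears as $\Pi_0\to0$.

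Following Lumley [1], Balkovsky, Fouxon and Lebedev [2] related this question to the principal Lyapunov exponent $\lambda_1$ of the solvent flow (see also Chertkov [3]). For $\lambda_1\tau<1$ they found a power tail of the elongations. Its exponent $\alpha>0$ is fixed by the requirement that $\langle|W|^\alpha\rangle$ grow as $e^{\alpha t/\tau}$, where $W$ is the deformation gradient. They argued that the back reaction cuts the tail off at $\Pi\sim\nu\lambda_1$, where $\nu$ is the viscosity. For $\alpha<2$ this gives

$$\langle{\rm tr}\,\Pi\rangle\sim\Pi_0^{\alpha/2}(\nu\lambda_1)^{1-\alpha/2}.\tag{1.1}$$

According to (1.1), the mean stress is suppressed by a power of the concentration all the way up to $\lambda_1\tau=1$.

This criterion underlies the later theory of polymer turbulence [4]. The passive tail has been confirmed numerically [5,6], and rigorous results exist for passive dumbbells in synthetic flows [7]. Boffetta, Celani and Musacchio [5] applied the theory in two dimensions and asked whether the limit of vanishing concentration is singular. We know of no published derivation of the threshold from the coupled equations.

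There is a reason to doubt the cutoff behind (1.1). Large stresses occupy thin strands, and a strand acts on the fluid through its tension, the stress times the thickness. This is familiar for steady flows with stagnation points [8], and a similar argument is used for the small-scale dynamo [9]. It suggests that the relevant quantity is the integral of $|W|^2$ over the fluid.

We prove that this is so for randomly kicked two-dimensional turbulence, without any closure. If $\Lambda$ is the typical growth rate of $\int|W|^2dx$, the threshold is $\Lambda\tau=2$. The interval $2/\Lambda<\tau<1/\lambda_1$ is never empty, and (1.1) fails throughout it. The main difficulty is that the polymers may alter the velocity gradient strongly just where the stress is concentrated. We therefore measure stretching by a functional of material curves that requires no control of this gradient.

Several tools are borrowed. Coupling of kicked flows follows Kuksin and Shirikyan [10], and the two-point Lyapunov function follows Baxendale and Stroock [11]. The charts and strips are finite-time versions of those of Pesin and Katok [12]. Fractional moments are standard for directed polymers [13], and the drift argument of Sec. IV is of the kind used in stochastic persistence [14].

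Section II introduces the equations and states the results. In Sec. III we study the deformation in the solvent. Sections IV and V treat the two sides of the threshold, and Sec. VI discusses the scope of the results. Appendix A contains the estimate for material curves, and Appendix B a control argument used in Sec. III.

## II. Basic Relations

### A. Equations of motion

The fluid fills the torus $(\mathbb R/2\pi\mathbb Z)^2$, and $dx$ is normalized to unit total area. We write $|\cdot|$ for the Euclidean or operator norm and $\|\cdot\|$ for the $L^2$ norm. In terms of the nonnegative tensor $A=\Pi+\Pi_0\mathbb 1$ the equations are

$$\partial_tv+(v\cdot\nabla)v+\nabla P=\nu\nabla^2v+\nabla\cdot A+\sum_n\eta_n\delta(t-n),\qquad\nabla\cdot v=0,\tag{2.1}$$

$$\partial_tA+(v\cdot\nabla)A=(\nabla v)A+A(\nabla v)^T-\frac2\tau(A-\Pi_0\mathbb 1)+\kappa\nabla^2A .\tag{2.2}$$

Here $(\nabla v)_{ij}=\partial_jv_i$, and $\kappa\ge0$ is the diffusivity of the molecules. The kicks are

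$$\eta_n=\sum_k{\rm Re}\left(\zeta_{n,k}e^{ik\cdot x}\right)k^\perp/|k| ,$$

with one term for each pair $\pm k\ne0$. The $\zeta_{n,k}$ are independent and uniform in discs of radii $b_k$. The radii depend only on $|k|$ and satisfy $c|k|^{-r}\le b_k\le C|k|^{-8}$ for some $r$. The viscosity and the strength of the kicks are arbitrary. The forcing is statistically invariant under translations and quarter-turns, which we call *symmetries*.

We consider any global classical solution with zero mean velocity and with bounded initial data independent of the kicks. For $\kappa>0$ global regularity is due to Constantin and Kliegl [15], whose estimates for the plane carry over to the torus. For $\kappa=0$ our results are a priori bounds. We take $\Pi_0\le1$ and $\tau$ in a fixed compact interval. Constants $c,C$ are independent of $\Pi_0$ and, except in Sec. IV, of $\kappa$.

The total stress $m=\int{\rm tr}A\,dx$ obeys

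$$\dot m=2\int A:\nabla v\,dx-\frac2\tau(m-2\Pi_0).\tag{2.3}$$

Thus $\langle{\rm tr}\,\Pi\rangle/\tau$ is the mean power that the polymers take from the flow, and we use it to measure the back reaction. Between kicks, $\|v\|^2+m$ decreases at the rate $2\nu\|\nabla v\|^2+2(m-2\Pi_0)/\tau$. The kicks are bounded, so after a transient, which we discard,

$$\|v\|^2+m\le R^2,\qquad\int_t^{t+1}\|\nabla v\|^2dt'\le C.\tag{2.4}$$

We write $u$ for a Newtonian solution, that is, a solution of (2.1) without $A$ and with the same kicks. We use the following standard properties [10].

- A solution started in the ball $\|u\|\le R$ is uniformly bounded in $H^6$ after time $1/2$. Its later states at integer times will be called *admissible*.
- On bounded sets, a unit time without kicks gives $\|u(1)\|_{H^j}\le C_j\|u(0)\|$ for every $j$.
- For data bounded in $H^1$, one has $\sup_x|\nabla u|\le C(1+t^{-1/2})$.

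Start $u$ from $v$ at a time $t_0$ at which $\|\nabla v\|\le C$, and put $w=v-u$. The kicks cancel in the equation for $w$. Its energy balance and (2.3) give

$$\frac d{dt}\left(\|w\|^2+m\right)+2\nu\|\nabla w\|^2\le2\sup_x|\nabla u|\left(\|w\|^2+m\right)+\frac{4\Pi_0}\tau .$$

By Gronwall's inequality,

$$\sup_{[t_0,t_0+t]}m+\int_{t_0}^{t_0+t}\|w\|_{H^1}^2dt'\le C_t\,[m(t_0)+\Pi_0].\tag{2.5}$$

### B. Lagrangian description

Let particles move according to $dx=u\,dt+\sqrt{2\kappa}\,dB$, where the Brownian motion $B$ is the same for all particles. This flow preserves area. Denote its Jacobian from time $t'$ to time $t$ by $W^B_{t',t}$, and put

$$G(t',x)=e^{-2(t-t')/\tau}\,E_B\left[(W^B_{t',t})^TW^B_{t',t}\right].$$

By the Feynman–Kac formula, $G$ solves the adjoint of the homogeneous part of (2.2) in the field $u$, with $G(t)=\mathbb 1$. Differentiating $\int G:A\,dx$ yields

$$m(t)=\int G(t_0):A(t_0)\,dx+\int_{t_0}^t\!dt'\!\int\left[\frac{2\Pi_0}\tau{\rm tr}\,G+A:\left(w\cdot\nabla G+2G\nabla w\right)\right]dx.\tag{2.6}$$

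This identity holds for any smooth incompressible $u$. In particular it holds for $u=v$, when the last term vanishes.

Without the superscript, $W_{j,n}(x)$ refers to the Newtonian flow with $\kappa=0$, and $x$ is the position at time $j$. We put

$$W_n=W_{0,n},\qquad Z_n=\int|W_n|^2dx .$$

Since $\det W=1$, we have $|W^{-1}|=|W|\ge1$. Fix $K\ge2$ that bounds $\exp\sup|\nabla u|$ and the second derivatives of the time-one maps, for all admissible initial states.

### C. The threshold and the scaling of the stress

Define

$$\lambda_1=\lim\frac1nE\int\ln|W_n|\,dx,\qquad\Lambda=\lim\frac1nE\ln Z_n,\qquad\Lambda(s)=\lim\frac1{sn}\ln E\,Z_n^s .\tag{2.7}$$

By $\langle{\rm tr}\,\Pi\rangle$ we mean the long-time average of $E\int{\rm tr}\,\Pi\,dx$. It is understood as an upper limit in upper bounds and as a lower limit in lower bounds.

We prove that there is $s_0\in(0,1]$ such that the following statements hold for $0<s\le s_0$.

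**(A)** *The limits (2.7) exist and do not depend on the initial state. The function $\Lambda(s)$ decreases to $\Lambda$ as $s\downarrow0$, and*

$$\Lambda>2\lambda_1>0 .$$

**(B)** *If $\Lambda(s)\tau<2$, there is $\kappa_0>0$ such that, for $0<\kappa\le\kappa_0$,*

$$\langle{\rm tr}\,\Pi\rangle\le C_\kappa\Pi_0^s .$$

**(C)** *If $\Lambda(s)\tau>2$, there are $\kappa_0,\Pi_*>0$ such that, for all $0\le\kappa\le\kappa_0$ and $0<\Pi_0\le\Pi_*$,*

$$\langle{\rm tr}\,\Pi\rangle\ge\Pi_0^s .$$

If $\Lambda\tau<2$, statement (B) applies for some $s>0$. If $\Lambda\tau>2$, statement (C) applies for every $s$. Together with (2.4) it then gives

$$\frac{\ln\langle{\rm tr}\,\Pi\rangle}{\ln\Pi_0}\to0\tag{2.8}$$

as $\Pi_0$ and $\kappa$ tend to zero in any manner, including $\kappa=0$. The critical value of the Weissenberg number $\lambda_1\tau$ is therefore

$${\rm Wi}_c=2\lambda_1/\Lambda<1 .\tag{2.9}$$

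Suppose next that $\Lambda<2/\tau<\Lambda(s_0)$. Since $s\Lambda(s)$ is convex and vanishes at zero, the equation

$$\Lambda(\theta)\,\tau=2\tag{2.10}$$

has a unique root in $(0,s_0)$. By (B) and (C), the ratio in (2.8) tends to $\theta$ when first $\Pi_0\to0$ and then $\kappa\to0$. This exponent replaces $\alpha/2$ in (1.1). The latter is determined by $E\int|W|^{2s}dx$, whereas $\theta$ is determined by $E\left(\int|W|^2dx\right)^s$.

## III. Deformation in the Solvent

### A. Long-time statistics

We first identify times at which the Newtonian flow forgets its past. Let $\delta_k=|k|^{-3}/2$. Call an integer time a *renewal* if three conditions hold:

1. Just before the kick, all Fourier amplitudes satisfy $|u_k|\le\delta_kb_k$.
2. Just after the kick, they satisfy $|u_k|\le(1-\delta_k)b_k$.
3. An auxiliary fair coin shows heads.

Given any past that satisfies the first condition, a renewal has probability $\frac12\prod_k(1-\delta_k)^2>0$. The velocity after a renewal has independent amplitudes, uniform in the discs of radii $(1-\delta_k)b_k$. This law, which we denote by $Q$, is symmetric and independent of the past.

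A long enough run of weak kicks ensures the first condition. Hence there are $S$ and $p_0>0$ such that, from any admissible state, time $S$ is a renewal with probability at least $p_0$. The first renewal time $\sigma$ thus has an exponential tail. Choose $s_0\le1$ with $EK^{4s_0\sigma}$ uniformly bounded. By Jensen's inequality, $EK^{4s\sigma}\le e^{c_0s}$ for $s\le s_0$.

Along any trajectory,

$$K^{-2\sigma}\le|W_n(x)|\,/\,|W_{\sigma,\sigma+n}(x_\sigma)|\le K^{2\sigma}.\tag{3.1}$$

The flow after time $\sigma$ is independent of the past, and its law is unchanged by a uniformly random translation. Averaging over this translation turns any probability measure $\omega$ on the torus into $dx$. Concavity of the power $s$ then gives, for every admissible initial state,

$$E\left(\int|W_n|^2d\omega\right)^s\le e^{c_0s}E_QZ_n^s .\tag{3.2}$$

Now $Z_{n+n'}\le Z_n\int|W_{n,n+n'}|^2d\omega$, where $\omega$ is the image at time $n$ of $|W_n|^2dx/Z_n$. By (3.2), the sequence $c_0+s^{-1}\ln E_QZ_n^s$ is subadditive. So is its limit as $s\to0$, which is $c_0+E_Q\ln Z_n$. Therefore

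$$\Lambda(s)=\inf_n\frac{c_0+s^{-1}\ln E_QZ_n^s}n,\qquad\Lambda=\inf_n\frac{c_0+E_Q\ln Z_n}n .$$

Exchanging the infima over $s$ and $n$ shows that $\Lambda(s)\downarrow\Lambda$. By (3.1) the limits are the same for all admissible initial states.

Weak diffusion cannot raise the growth rate appreciably. Put $H_n=\int E_B|W^B_{0,n}|^2d\omega$ and fix $\Lambda'>\Lambda(s)$. Choose $T$ with $2^se^{c_0s}E_QZ_T^s\le e^{s\Lambda'T}$. The uniform bounds on $u$ give $\kappa_0>0$ such that $E_B|W^B_{0,T}(x)|^2\le2|W_T(x)|^2$ for $\kappa\le\kappa_0$, for all $x$ and all kicks. Applying (3.2) to successive blocks of length $T$, we obtain

$$EH_n^s\le Ce^{s\Lambda'n},\tag{3.3}$$

uniformly in $\omega$ and in the admissible initial state.

### B. Comparison with the Lyapunov exponent

Start the flow from $Q$, and let $g_1,g_2,\dots$ be the flow maps between successive renewals. These *cycles* are independent and identically distributed, with a symmetric law. Their durations $\ell_i$ have exponential tails. In Appendix B we prove the following property.

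**(R)** *For every solenoidal trigonometric polynomial $u_*$ of zero mean, the time-one map of $u_*$ lies in the $C^1$ support of $g_1$.*

By translation invariance, the matrices $M_i=Dg_i$ along any trajectory are independent and identically distributed. By (R), their support contains the exponential of every traceless matrix. Their law is therefore strongly irreducible and proximal, and $\ln|M_i|$ has an exponential moment.

For such laws on $SL_2(\mathbb R)$ the Lyapunov exponent $\hat\lambda$ is positive [16]. There is also a continuous function $\psi$ of the direction such that

$$E[\ln|Me|+\psi(Me)]-\psi(e)=\hat\lambda$$

for every unit vector $e$ (Ref. [17], Sec. 4.3). The $n$-th renewal occurs at time $nE\ell+O(\sqrt n)$ in the mean, and $\ln|W|$ changes by at most $\ln K$ per unit time. Hence the exponents per cycle are $E\ell$ times those per unit time. In particular $\lambda_1=\hat\lambda/E\ell>0$.

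Put

$$\varphi(g;x,e)=\ln|Dg(x)e|+\psi(Dg(x)e)-\psi(e).$$

Then $E\varphi=\hat\lambda$ for all $(x,e)$, and $|\varphi|\le C\ell$. Give all particles the same initial direction. After $n$ cycles assign to each the weight $\exp(q\sum_{i\le n}\varphi_i)$, where $0<q<1$. Let $\mathcal Z_n$ be the total weight, and let $\mu_n$ be the normalized weighted distribution of positions and directions. Then

$$E\ln\mathcal Z_n=nq\hat\lambda+\sum_{i<n}E\,\Gamma(\mu_i),\qquad\Gamma(\mu)=E\ln\int e^{q\varphi}d\mu-q\hat\lambda\ge0 .\tag{3.4}$$

The last inequality is Jensen's.

It is strict if the support of $\mu$ contains two points $(x,e)$ and $(x',e')$ with $x\ne x'$. Indeed, choose $u_*$ that vanishes at $x$ and $x'$, with $\nabla u_*(x)e=e$ and $\nabla u_*(x')=0$. For its time-one map, $\varphi$ equals $1$ at the first point and $0$ at the second. By (R) and continuity, $\varphi$ is nonconstant on the support of $\mu$ with positive probability.

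It remains to show that $\mu_n$ does not collapse to a point. Choose $j$ with $j\hat\lambda\ge2+2\sup|\psi|$, and put $L=\ell_1+\dots+\ell_j$. Let $\rho$ be the factor by which $j$ cycles change the distance between two particles, so that $|\ln\rho|\le L\ln K$. By dominated convergence, $E\ln\rho\ge1$ for all pairs closer than some $d_0$.

Since $L$ has an exponential moment, expansion in $\beta$ gives $E\rho^{-\beta}\le1-\beta/2$ for these pairs, for some small $\beta\in(0,1)$. The $j$ cycles change the normalized weight of a pair by at most $e^{CqL}$. Fix $q$ so small that

$$E\left[e^{CqL}\rho^{-\beta}\right]\le1-\beta/4 .$$

For pairs farther apart than $d_0$, the weighted mean of the new distance to the power $-\beta$ is bounded. The energy $\mathcal V(\mu)=\iint{\rm dist}(x,x')^{-\beta}d\mu\,d\mu$ therefore obeys

$$E\,\mathcal V(\mu_{n+j})\le(1-\beta/4)\,E\,\mathcal V(\mu_n)+C .$$

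It is finite initially. Hence, at each multiple of $j$, we have $\mathcal V\le C'$ with probability at least $1/2$.

The set $\{\mathcal V\le C'\}$ is weakly compact, and $\Gamma$ is continuous and positive on it. So (3.4) gives $E\ln\mathcal Z_n\ge nq\hat\lambda+c\lfloor n/j\rfloor$ with $c>0$. Finally,

$$\mathcal Z_n\le C\int|W|^qdx\le C\left(\int|W|^2dx\right)^{q/2},$$

where $W$ is the Jacobian of $n$ cycles. Thus $\Lambda\,E\ell\ge2\hat\lambda+2c/(qj)$, which completes the proof of (A).

The same argument shows that $\int|W_n|\,dx$ grows strictly faster than $e^{\lambda_1n}$. For this flow it rules out the equality of the two rates proposed in [18].

## IV. Passive Regime

Here we prove (B). Fix $\Lambda'$ between $\Lambda(s)$ and $2/\tau$, and fix $\kappa\in(0,\kappa_0]$ so that (3.3) holds. In this section constants may depend on $\kappa$.

Let $N^2=\|A\|^2+\Pi_0^2$. Multiplying (2.2) by $A$ and using Ladyzhenskaya's inequality, we find

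$$\frac d{dt}N^2+\kappa\|\nabla A\|^2\le C\left(1+\|\nabla v\|^2\right)N^2 .$$

Put $\bar m=\Pi_0+\sup_{[t,t+1]}m$. Nash's inequality gives $\|\nabla A\|^2\ge cN^4/\bar m^2-C\bar m^2$ on this interval. Thus $y=1+N^2/\bar m^2$ obeys $\dot y\le C(1+\|\nabla v\|^2)y-cy^2$. Integrating the inequalities for $N^2$ and for $1/y$ with the help of (2.4), we obtain

$$\sup_{[t,t+1]}N\le CN(t),\qquad N(t+1)\le C\Big(\Pi_0+\sup_{[t,t+1]}m\Big).\tag{4.1}$$

Take the origin at an integer time. By (2.4) there is $t_0\in[0,1/2]$ with $\|\nabla v(t_0)\|\le C$. Start $u$ from $v(t_0)$, so that $u(1)$ is admissible. On the interval $[1,n+2]$, estimates (2.5) and (4.1) give

$$\int\|w\|_{H^1}^2dt\le C_nN(0),\qquad\|A\|\le C_nN(0).$$

Apply (2.6) from time $1$ to any $t\in[n+1,n+2]$. The function $G$ is bounded in $C^1$ by a constant $C_n$, so the term containing $w$ is at most $C_nN(0)^{3/2}$. The first term is at most $Ce^{-2n/\tau}H_nm(1)$, where $H_n$ is computed from time $1$ with $d\omega={\rm tr}A(1)\,dx/m(1)$. Using (4.1) once more,

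$$N(n+2)\le Ce^{-2n/\tau}H_nN(0)+C_n\left[N(0)^{3/2}+\Pi_0\right].$$

The first constant does not depend on $n$. By (3.3) we can choose $n$, and then $\delta>0$, so that the expectation given the past satisfies

$$E\,N(n+2)^s\le\tfrac12N(0)^s+C\Pi_0^s\qquad\text{if }N(0)\le\delta .\tag{4.2}$$

We must also exclude a self-sustained state of large stress. Let $F=\min(N,\delta)^s$. By (4.2), a block of $n+2$ periods raises the conditional mean of $F$ by at most $C\Pi_0^s$. If $N\le\delta$, it halves $F$ up to this error.

Suppose that $N>\delta$. With probability at least some $p>0$, the kicks in the next $J$ blocks are so weak that the energy balance and (4.1) give $F\le\delta^s/2$ at their end. Here $J$ and $p$ are independent of $\Pi_0$, provided $\Pi_0$ is small.

In both cases, over $J$ blocks,

$$E\,F_{\rm new}\le(1-c)F_{\rm old}+C\Pi_0^s .$$

Hence $\limsup EF\le C\Pi_0^s$, and by (4.1) this holds at all intermediate times as well. Since $m\le\min(\sqrt2N,R^2)\le CF$, statement (B) follows for small $\Pi_0$. For the remaining $\Pi_0$ it follows from (2.4).

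## V. Strong Back Reaction

We now prove (C). Assume $\Lambda(s)\tau>2$, and put

$$\varepsilon=\frac s{800}\left[\Lambda(s)-\frac2\tau\right],\qquad D=e^{13\varepsilon T}.$$

The integer $T$ will be chosen large, independently of $\Pi_0$ and $\kappa$.

### A. Stretching of material curves

For a Lipschitz curve $\gamma:[0,1]\to\mathbb R^2$, regarded as the lift of a curve on the torus, define

$$Y_d(\gamma)=\sup\sum_i\frac1{|I_i|}.$$

The supremum is over finite families of parameter intervals $I_i$ with disjoint interiors, such that the images of the two ends of each interval are at least $d$ apart. By the Cauchy–Schwarz inequality,

$$\int_0^1|\gamma'|^2dy\ge d^2\,Y_d(\gamma).\tag{5.1}$$

Unlike the left side, $Y_d$ is stable under small displacements:

$$Y_{d-2\delta}(\tilde\gamma)\ge Y_d(\gamma)\qquad\text{if }\sup|\tilde\gamma-\gamma|\le\delta .\tag{5.2}$$

Let $e$ be a unit vector with $|W_T(x)e|=|W_T(x)|$, and put $a_k=\ln|W_k(x)e|$. Call $x$ *regular* if, for some such $e$,

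$$a_j\ge a_k-\varepsilon T\qquad\text{for all }0\le k\le j\le T .$$

Let $Z_T^\circ$ be the integral of $|W_T|^2$ over the regular points. Appendix A proves the following for large $T$.

**(S)** *Fix a realization of the flow over $T$ periods with $Z_T^\circ\ge D^{39}$, and fix a curve $\gamma$. Let $\Phi$ be the flow map conjugated by a uniformly random symmetry. Then, with probability at least $D^{-20}$,*

$$Y_{D^{-7}/2}(\Phi\gamma)\ge D^{-39}Z_T^\circ\;Y_{D^{-9}}(\gamma).$$

Regular points carry essentially all of $Z_T$. Indeed, at any other point $|W_T|\le e^{-\varepsilon T}|W_k||W_{j,T}|$ for some $k<j$. Therefore

$$Z_T\le Z_T^\circ+e^{-2\varepsilon T}\sum_{k<j}\int|W_k(x)|^2|W_{j,T}(x_j)|^2dx .$$

By (3.2), each integral has $s$-th moment at most $e^{c_0s}E_QZ_k^s\,E_QZ_{T-j}^s\le e^{s\Lambda(s)T+o(T)}$. Since the power $s$ is subadditive, it follows that $E_Q(Z_T^\circ)^s\ge e^{s\Lambda(s)T-o(T)}$.

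Split the range $1\le Z_T^\circ\le K^{2T}$ into $O(T)$ intervals of equal logarithmic length. We find a level $z\le K^{2T}$ such that

$$z^s\,P_Q(Z_T^\circ\ge z)\ge e^{s\Lambda(s)T-o(T)} .$$

In particular $z\ge D^{39}$ for large $T$. Put

$$h=zD^{-39},\qquad\tilde h=he^{-2(S+T)/\tau},\qquad p_1=\tfrac12p_0D^{-20}P_Q(Z_T^\circ\ge z).$$

Since $D^{60}=e^{780\varepsilon T}$, we can now fix $T$ so large that

$$p_1\tilde h^s\ge e^{\varepsilon T},\qquad K^{-S}D^{-7}/4\ge D^{-9}.\tag{5.3}$$

In particular $1<\tilde h\le K^{2T}$.

### B. A material line in the polymer flow

Take the origin at any integer time, and let $t_k=k(S+T)$. At a time uniformly distributed in $[-1,0]$, mark the line $(2\pi y,y_0)$, $0\le y\le1$, with $y_0$ uniformly distributed. Let the line be carried by the true velocity $v$ and the Brownian shift. Denote its position at time $t_k$ by $\gamma_k$, and put $\mathcal E_k=\int_0^1|\gamma_k'|^2dy$. Identity (2.6) with $u=v$ gives

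$$E\,\mathcal E_k\le C\Pi_0^{-1}e^{2t_k/\tau}E\,m(t_k).\tag{5.4}$$

For each window $[t_k,t_{k+1}]$ we introduce its own Newtonian flow $u_k$, with its own coins. By Chebyshev's inequality there is a time in $[t_k-1,t_k-\frac12]$ at which

$$\|\nabla v\|\le C,\qquad m\le8\int_{t_k-1}^{t_k}m\,dt .$$

Start $u_k$ from $v$ at such a time. The state $u_k(t_k)$ is admissible and is determined by the past. Let $\Phi_k$ be the flow map of $u_k$ over the window, and let $w_k=v-u_k$.

Choose $\delta>0$ with the following property. If $\int|w_k|\,dt\le\delta$ along the path of a particle, and the Brownian shift within the window stays below $\delta$, then the particle ends within $D^{-7}/16$ of its image under $\Phi_k$. Such a $\delta$ exists by Gronwall's inequality, which here involves only the gradient of $u_k$. Choose $\kappa_0$ so that, for $\kappa\le\kappa_0$, the shift stays below $\delta$ with probability at least $1/2$.

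Call the window *successful* if three conditions hold:

1. The flow $u_k$ has a renewal at time $t_k+S$.
2. Over the remaining $T$ periods, $Z_T^\circ\ge z$, and the inequality in (S) holds for the curve obtained by carrying $\gamma_k$ with $u_k$ to time $t_k+S$.
3. The Brownian shift stays below $\delta$.

After a renewal the flow is symmetric in law and independent of that curve. Hence, whatever the past, the window is successful with probability at least $p_1$.

Put $d=D^{-7}/4$. The first $S$ periods contract distances by at most $K^S$. By (5.3), a successful window therefore gives $Y_{2d}(\Phi_k\gamma_k)\ge hY_d(\gamma_k)$. By (5.2),

$$Y_d(\gamma_{k+1})\ge h\,Y_d(\gamma_k)\qquad\text{provided}\qquad\sup|\gamma_{k+1}-\Phi_k\gamma_k|\le d/2 .\tag{5.5}$$

The ends of $\gamma_0$ are $2\pi$ apart, so $Y_d(\gamma_0)\ge1$.

Let $n$ be the least integer with $d^2\tilde h^n\ge\Pi_0^{-1}$. Then $n=O(\ln\Pi_0^{-1})$. By (5.3) and $\tilde h\le K^{2T}$, the first $n$ windows are all successful with probability at least

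$$p_1^n\ge\tilde h^{-sn}e^{\varepsilon Tn}\ge c\,\Pi_0^{s-2a},\qquad a=\frac\varepsilon{4\ln K}.\tag{5.6}$$

### C. Lower bound on the stress

Put $\mathcal M=\Pi_0+\int_{-1}^{t_n}m\,dt$. By (2.5), for $k<n$,

$$m(t_{k+1})+\int_{t_k}^{t_{k+1}}\|w_k\|_{H^1}^2dt\le C\mathcal M .\tag{5.7}$$

Choose a fixed $j$ such that $\Pi_0^{j-3}e^{2t_n/\tau}\to0$ as $\Pi_0\to0$. Call a label $y$ *exceptional* in window $k$ if $\int|w_k|\,dt>\delta$ along its path. Consider four events.

1. $\mathcal M>\Pi_0^a$. This has probability at most $\Pi_0^{-a}E\mathcal M$.
2. $\mathcal E_k>\Pi_0^{-3}e^{2t_k/\tau}$ for some $k\le n$. By (5.4) and (2.4), this has probability at most $Cn\Pi_0^2$.
3. $\mathcal M\le\Pi_0^a$, but in some window the exceptional labels have measure at least $\Pi_0^j$.
4. $\mathcal E_n\ge\Pi_0^{-1}e^{2t_n/\tau}$. By (5.4) and (5.7), this has probability at most $CE\mathcal M$.

To estimate the third event, note that a particle with uniform labels $(y,y_0)$ remains uniformly distributed on the torus. In two dimensions $H^1\subset L^p$ for every finite $p$. Suppose $\mathcal M\le\Pi_0^a$. Then Minkowski's inequality and (5.7) bound the $L^p$ norm of $\int|w_k|\,dt$, taken over the labels, by $C_p\Pi_0^{a/2}$. The mean measure of the exceptional labels is thus at most $C_p'\Pi_0^{ap/2}$. Taking $ap/2\ge j+2$ shows that the third event has probability at most $Cn\Pi_0^2$.

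Now suppose that all $n$ windows are successful and that none of the first three events occurs. In each window, every label $y$ lies within $\Pi_0^j$ of a nonexceptional label $y'$. At both ends of the window,

$$|\gamma(y)-\gamma(y')|\le\left(\mathcal E\,|y-y'|\right)^{1/2}\le\left(\Pi_0^{j-3}e^{2t_n/\tau}\right)^{1/2}\to0 .$$

The particle $y'$ ends within $d/4$ of its Newtonian image, and $\Phi_k$ is uniformly Lipschitz. So for small $\Pi_0$ every particle of the line ends within $d/2$ of its Newtonian image. Then (5.5) applies in all windows, and (5.1) gives

$$\mathcal E_n\ge d^2h^n\ge\Pi_0^{-1}e^{2t_n/\tau}.$$

This is the fourth event.

Success in all windows therefore implies one of the four events. Comparing the probabilities with (5.6), we obtain

$$c\,\Pi_0^{s-2a}\le C\Pi_0^{-a}E\mathcal M+Cn\Pi_0^2 .$$

Hence $E\mathcal M\ge c\,\Pi_0^{s-a}$ for small $\Pi_0$. The interval $[-1,t_n]$ has length $O(\ln\Pi_0^{-1})$, and $a>0$. So the average of $Em-2\Pi_0$ over this interval exceeds $\Pi_0^s$ for small $\Pi_0$. The origin was arbitrary and no constant depended on $\kappa\le\kappa_0$. This proves (C).

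## VI. Conclusion

We have located the onset of back reaction in the coupled equations of two-dimensional polymer turbulence. It occurs at $\Lambda\tau=2$, which corresponds to a Weissenberg number strictly below one at every Reynolds number. In the interval $2/\Lambda<\tau<1/\lambda_1$ a typical passive molecule is coiled. Nevertheless, the power taken from the flow is not suppressed by any power of the concentration, contrary to (1.1). In this sense the dilute limit considered in [5] is anomalous already below the coil-stretch transition. The passive tail found in [2] is unaffected. What changes is the rule for cutting it off.

The results have definite limits.

- Statement (C) is uniform in the diffusivity and includes $\kappa=0$. Statement (B) requires $\kappa>0$, and its constant depends on $\kappa$.
- Above the threshold we have proved that the scaling exponent is zero. We have not proved that the stress has a positive limit, so a logarithmic decay is not excluded.
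- The exponent (2.10) is established only for $\theta<s_0$.
- Two dimensions enter through Navier–Stokes regularity, the embedding $H^1\subset L^p$, and the geometry of strips. The three-dimensional problem remains open.

## Appendix A: Proof of (S)

Throughout, $T$ is large enough for $D$ to exceed any required constant multiple of $T$. Group the regular points by the integer part of $\ln|W_T|$. There are an integer $\rho$ and a set $X$ of regular points, with $|W_T|\ge e^\rho$ on $X$, such that

$$|X|\,e^{2\rho}\ge\frac{Z_T^\circ}{e^2(1+T\ln K)} .\tag{A1}$$

Here $|X|$ is the normalized area. In particular $e^\rho\ge2D^3$.

**Charts.** Let $x\in X$, let $x_k$ be its orbit, and let $e_k$ be the unit vector along $W_ke$. In the frames $(e_k,e_k^\perp)$ the one-step Jacobian is upper triangular. Its diagonal entries are $l_k=e^{a_{k+1}-a_k}$ and $1/l_k$, and we denote its off-diagonal entry by $c_k$. Put

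$$f_k=e_k^\perp-e_k\sum_{i=k}^{T-1}\frac{c_i}{l_i}\,e^{-2(a_i-a_k)} .$$

The Jacobian maps $f_k$ to $f_{k+1}/l_k$. Regularity gives $|f_k|\le1+TK^2e^{2\varepsilon T}$. Since $f_T=e_T^\perp$ and $e$ is a principal direction of $W_T$, we have $f_0=e_0^\perp$.

Let $\bar a_k=\max_{i\le k}a_i$, so that $0\le\bar a_k-a_k\le\varepsilon T$. Near $x_k$ use the coordinates $\xi=(\xi_1,\xi_2)$ defined by

$$x_k+\xi_1e^{a_k-\bar a_k}e_k+\xi_2e^{\bar a_k-a_k}f_k .$$

Each chart has unit determinant, and it and its inverse have norm at most $e^{4\varepsilon T}$. The chart at $k=0$ is an isometry. In these coordinates one step of the flow is

$$\xi\mapsto(\chi_k\xi_1,\;\xi_2/\chi_k)+\mathcal N_k(\xi),\qquad\chi_k=e^{\bar a_{k+1}-\bar a_k}\ge1,\qquad\prod_k\chi_k\ge e^\rho .$$

On the box $\max|\xi_i|\le b$, the remainder $\mathcal N_k$ is at most $Db^2$ and has Lipschitz constant at most $Db$ in the maximum norm. Let $\mathcal B_b(x)$ be the set of points whose orbits stay in these boxes for $0\le k\le T$.

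**Area.** Let $b=D^{-3}$, and take two points of $\mathcal B_b(x)$ with the same initial $\xi_2$. Consider the difference $\delta\xi$ of their orbits. While $|\delta\xi_2|\le|\delta\xi_1|$, one step multiplies $|\delta\xi_1|$ by at least $\chi_k(1-D^{-2})$ and raises the ratio $|\delta\xi_2/\delta\xi_1|$ by at most $3D^{-2}$.

The ratio therefore stays below one for all $T$ steps, and $|\delta\xi_1|$ grows by at least $e^\rho/2$. Every slice of $\mathcal B_b(x)$ at fixed $\xi_2$ thus has diameter at most $4be^{-\rho}$. Hence

$$|\mathcal B_{D^{-3}}(x)|\le e^{-\rho}.\tag{A2}$$

**Strips.** Put $r_1=D^{-6}$, and call $\mathcal B_{r_1}(x)$ the *strip* of $x$. Choose a maximal family of points $x^1,\dots,x^J\in X$ whose strips are disjoint. The strip of any $x\in X$ meets the strip of some $x^i$. Their orbits then stay within $4D^{-5}$ of each other, so $x\in\mathcal B_{D^{-3}}(x^i)$. By (A2),

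$$J\ge|X|\,e^\rho .\tag{A3}$$

**Crossing.** Put $r_0=D^{-9}$. Say that an arc *crosses* the strip of $x$ if it lies in the initial box of size $2r_0$ and its ends have $\xi_1\le-r_0/4$ and $\xi_1\ge r_0/4$. We claim that it then has a subarc inside the strip whose ends are at least $D^{-7}/2$ apart at time $T$.

Define

$$h_0=r_0/4,\qquad h_{k+1}=\min\left(\chi_kh_k-D^{-11},\;r_1/2\right).$$

On the box of size $r_1$ the remainder is at most $D^{-11}$. By induction and the intermediate value theorem, there are nested subarcs with the following property. The image of the $k$-th subarc at time $k$ lies in

$$|\xi_1|\le h_k,\qquad|\xi_2|\le2r_0+kD^{-11}\le r_1,$$

and joins the two sides $\xi_1=\pm h_k$.

Since $h_k\ge r_0/4-TD^{-11}\ge r_0/8$, we have $D^{-11}\le8D^{-2}h_k$. Consequently

$$h_T\ge(1-8D^{-2})^T\min\left(h_0e^\rho,\;r_1/2\right)\ge r_1/4 .$$

The ends of the last subarc are thus at least $r_1/(2D)=D^{-7}/2$ apart, as claimed.

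**Random symmetry.** Take a family of intervals that realizes at least half of $Y_{r_0}(\gamma)$. Shorten each interval $I$ to the first exit of its arc from the disc of radius $r_0$ about its starting point. This only increases $1/|I|$. Now move all the strips by the random symmetry.

Fix an interval $I$ and a strip. With probability at least $1/2$, the quarter-turn makes the component of the chord along $e_0$ at least $r_0/\sqrt2$ in modulus. If, in addition, the translation brings the point $x^i$ within $r_0/10$ of the midpoint of the chord, the arc crosses the strip. A crossing therefore has probability at least

$$\frac{r_0^2}{800\pi}\ge q_0:=D^{-19}.$$

By (A2), the set of parameters in $I$ that are mapped into the strip has mean measure at most $|I|e^{-\rho}$. By Markov's inequality, with probability at least $q_0/2$ the arc crosses the strip and this measure is at most $2|I|e^{-\rho}/q_0$. Call such a pair of an interval and a strip *good*. A good pair supplies a subinterval $I'$ with

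$$\frac1{|I'|}\ge\frac{q_0e^\rho}{2|I|},$$

whose ends are mapped at least $D^{-7}/2$ apart. The subintervals supplied by different pairs have disjoint interiors.

Weight each pair by $1/|I|$. The weighted fraction of good pairs lies in $[0,1]$ and has mean at least $q_0/2$. It is therefore at least $q_0/4$ with probability at least $q_0/4\ge D^{-20}$. On this event, (A3) and (A1) give

$$Y_{D^{-7}/2}(\Phi\gamma)\ge J\cdot\frac{q_0}4\cdot\frac{q_0e^\rho}2\cdot\frac{Y_{r_0}(\gamma)}2\ge D^{-39}Z_T^\circ\,Y_{r_0}(\gamma).$$

This is (S).

## Appendix B: Proof of (R)

Put $\eta_*=-\nu\nabla^2u_*/J$. For large $J$, this field lies in the $H^6$ supports of both $Q$ and the law of the kicks. Start with velocity $\eta_*$, and apply the kick $\eta_*$ at the times $1,\dots,J-1$.

The resulting solution is $O(1/J)$ in every Sobolev norm, uniformly on $[0,J]$. The time integral of its nonlinear term is therefore also $O(1/J)$. Integrating the Navier–Stokes equation and inverting the Laplacian, we find

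$$\int_0^tu\,dt'=\frac tJ\,u_*+O(1/J)$$

in every Sobolev norm.

In the slow time $t/J$ the velocity is thus bounded in $C^3$, and its time integrals converge in $C^2$ to those of $u_*$. By integration by parts and Gronwall's inequality, the flow map over $[0,J]$ converges in $C^1$ to the time-one map of $u_*$ as $J\to\infty$.

For large $J$, the velocity just before time $J$ satisfies the first renewal condition with a margin. Both this property and the closeness of the flow map persist under small changes of the initial velocity and of the kicks in $H^6$. Such data have positive probability. So does the further event that the coins show tails before time $J$ and that a renewal occurs at time $J$. On this event the flow map is the cycle $g_1$, which proves (R).
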